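\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Volume density along geodesics]{Ricci curvature and volume density along geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C21.}
\keywords{Gromov-Hausdorff convergence, Ricci curvature, regular set, heat flow.}

\begin{abstract}
We prove that the Bishop-Gromov density of an $\RCD(K,N)$ space is constant on the interior of every minimal geodesic.
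For noncollapsed Ricci limit spaces this confirms a conjecture of Naber and shows that the regular set is convex.
For general limit spaces we prove an $H^{1,2}$-estimate for the volumes of small balls centered at regular points of a geodesic.
Collapsed examples show that this estimate is optimal, that the Lipschitz estimate conjectured by Naber is false, and that the regular set need not be convex.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M_\infty,\upsilon)$ be a \textit{Ricci limit space}, that is, a pointed measured Gromov-Hausdorff limit of complete $n$-dimensional Riemannian manifolds with a uniform lower Ricci curvature bound and renormalized volume measures.
It is \textit{noncollapsed} if the volumes of the unit balls at the base points stay away from zero. In that case $\upsilon$ is a multiple of the Hausdorff measure $H^n$, and we take $\upsilon=H^n$.
A point is \textit{regular} if, for some $k$, all of its tangent cones are isometric to $\R^k$.
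Cheeger-Colding \cite{CC} showed that the set $\mathcal R$ of regular points has full measure.

In \cite{Ho} Honda carried the second order calculus of the approximating manifolds over to $M_\infty$.
He obtained a Bochner inequality with a Hessian term. He also showed, for a dense class of functions on a noncollapsed limit, that the Laplacian of $\upsilon$ is given by the trace of the Hessian.
This identity says that $\upsilon$ carries no weight. It later became the key to proving that a finite Bishop-Gromov density is constant \textit{almost everywhere} \cite{Ho2,BGHZ}.
Statements of this kind give no information on an individual geodesic, which is a null set and may lie in the singular set.

This paper concerns two questions about individual geodesics.
We call a set \textit{convex} if it contains every minimal geodesic between two of its points.

\medskip
\textbf{Question 1}: How does the volume of a small ball change when its center moves along a minimal geodesic?

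\textbf{Question 2}: Is $\mathcal R$ convex?
\medskip

On an Alexandrov space, Petrunin \cite{Pe} proved that the tangent cones along the interior of a geodesic are isometric, which answers both questions.
Colding-Naber \cite{CN} showed that this fails on noncollapsed Ricci limit spaces, but that the tangent cones still vary H\"older continuously, with an exponent depending on $n$.
They deduced that the regular points form a closed subset of the interior of a geodesic, and that $\mathcal R$ is convex in an almost everywhere sense.
They obtained convexity itself for noncollapsed limits with a \textit{two-sided} Ricci bound, where $\mathcal R$ is open.
Deng \cite{De} extended the H\"older estimate to $\RCD$ spaces.
Under a lower bound alone $\mathcal R$ need not be open, and to our knowledge Question 2 has remained unanswered.

On Question 1, Naber \cite[Conjecture 3.3]{Na} conjectured that the following hold for a minimal geodesic $\gamma:(-2,2)\to M_\infty$ and $s,t\in(-1,1)$:
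\begin{enumerate}
\item[\textbf{(C)}] If $M_\infty$ is noncollapsed, then $\upsilon(B_r(\gamma(t)))/\upsilon(B_r(\gamma(s)))\to1$ as $r\to0$.
\item[\textbf{(L)}] In general this ratio changes at a Lipschitz rate, i.e., it differs from $1$ by at most $C|t-s|$.
\end{enumerate}

We prove \textbf{(C)}, disprove \textbf{(L)}, and answer Question 2 in both the noncollapsed and the collapsed case.
The positive results hold on every $\RCD(K,N)$ space $(X,d,\upsilon)$ with $K\in\R$ and $1<N<\infty$, a class which contains all Ricci limit spaces.
The \textit{Bishop-Gromov density} of such a space is
\[
\Theta(x):=\lim_{r\to0}\frac{\upsilon(B_r(x))}{\omega_Nr^N}\in(0,\infty],\qquad \omega_N:=\frac{\pi^{N/2}}{\Gamma(1+N/2)}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma:[0,L]\to X$ be a minimal geodesic in an $\RCD(K,N)$ space.
Then $\Theta\circ\gamma$ is constant on $(0,L)$, and this constant is at least $\max\{\Theta(\gamma(0)),\Theta(\gamma(L))\}$.
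\end{theorem}

The first application gives \textbf{(C)} and the convexity of the regular set.

\begin{corollary}\label{convex}
Let $(X,d,H^n)$ be an $\RCD(K,n)$ space, for instance a noncollapsed Ricci limit space, and let $\gamma:[0,L]\to X$ be a minimal geodesic. Then:
\begin{enumerate}
\item $H^n(B_r(\gamma(t)))/H^n(B_r(\gamma(s)))\to1$ as $r\to0$ for all $s,t\in(0,L)$.
\item If one point of $\gamma$ is regular, possibly an endpoint, then every interior point is regular. In particular $\mathcal R$ is convex.
\item The sets $\{\Theta\ge\theta\}$ and $\{\Theta>\theta\}$ are convex for every $\theta$.
\end{enumerate}
\end{corollary}

The second application is an estimate on smooth manifolds: a lower bound for the volume ratio travels along a minimal geodesic with arbitrarily small loss.
Let $V(r)$ be the volume of a ball of radius $r$ in $n$-dimensional hyperbolic space.

\begin{corollary}\label{effective}
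For all $n\ge2$ and $D,\epsilon>0$ there is $r_0=r_0(n,D,\epsilon)>0$ with the following property.
If $M^n$ is complete with $\Ric\ge-(n-1)$ and $\gamma:[0,L]\to M$ is a minimal geodesic with $L\le D$, then
\[
\frac{\vol\,B_r(\gamma(t))}{V(r)}\ge\frac{\vol\,B_1(\gamma(0))}{V(1)}-\epsilon
\qquad\text{for all }0\le t\le L-\epsilon\text{ and }0<r\le r_0.
\]
\end{corollary}

On a collapsed space $\Theta$ is usually infinite, and Question 1 needs a different answer.
Let $h_s$ be the heat flow on probability measures, and put
\[
\mathcal E_\tau(x):=\frac1\tau\int_0^\tau\Ent(h_s\delta_x)\,ds.
\]
This is a smoothed version of $-\log\upsilon(B_{\sqrt\tau}(x))$.

\begin{theorem}\label{sobolev}
Let $\gamma:[0,L]\to X$ be a minimal geodesic in an $\RCD(K,N)$ space and let $0<\delta<L/2$. There is $C=C(K,N,L,\delta)$ such that the following hold.
\begin{enumerate}
\item For every $0<\tau\le1$ the function $\mathcal E_\tau\circ\gamma$ is absolutely continuous on $[\delta,L-\delta]$, and $\int_\delta^{L-\delta}|(\mathcal E_\tau\circ\gamma)'|^2dt\le C$.
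\item If $\delta\le t_0<\dots<t_l\le L-\delta$ and all $\gamma(t_i)$ are regular, then
\[
\limsup_{r\to0}\sum_{i=1}^l\frac1{t_i-t_{i-1}}\left|\log\frac{\upsilon(B_r(\gamma(t_i)))}{\upsilon(B_r(\gamma(t_{i-1})))}\right|^2\le C.
\]
\end{enumerate}
\end{theorem}

In particular, between regular points the volume ratio is H\"older continuous with exponent $1/2$ in every dimension.
The last theorem shows that Corollary \ref{convex} fails under collapse and that the class $H^{1,2}$ is the right one.

\begin{theorem}\label{example}
Let $Z\subset\R$ be closed and let $f\in H^{1,2}(\R)$ have compact support.
There exist a four-dimensional limit $(X,\upsilon)$ of complete metrics on $\R^4\times S^2$ with a uniform lower Ricci bound, a line $\gamma:\R\to X$, and a Lipschitz function $\psi$ on $\R$ such that:
\begin{enumerate}
\item $\gamma$ is the only minimal geodesic between any two of its points.
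\item $\gamma(t)$ is regular if and only if $t\in Z$.
\item For all $s,t\in Z$,
\[
\lim_{r\to0}\log\frac{\upsilon(B_r(\gamma(t)))}{\upsilon(B_r(\gamma(s)))}=(f+\psi)(t)-(f+\psi)(s).
\]
\end{enumerate}
\end{theorem}

For $Z=\{0,1\}$ we get two regular points whose unique geodesic has only singular interior points.
For $Z=\R$ and $f(t)=|t|^{3/4}$ near $0$ we get a counterexample to \textbf{(L)}, even in the limit $r\to0$.

We now describe the proof of Theorem \ref{main}, which does not use \cite{CN} or \cite{De}.
Place Dirac masses at $l+1$ equally spaced interior points of $\gamma$, let them diffuse for a short time $\tau$, and measure the resulting chain in the Wasserstein distance.
Since $\gamma$ is minimal, the chain can lose only $O(\tau)$ of its length, uniformly in $l$.
On the other hand, a link of length $\ell$ whose ends have different densities loses about $\tau|\Delta\log\Theta|/\ell$, where $\Delta\log\Theta$ is the difference of $\log\Theta$ between its ends.
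Letting $l\to\infty$ forces the density to be constant.

The estimate for one link comes from the evolution variational inequality of Erbar-Kuwada-Sturm \cite{EKS}.
If both ends diffuse at the same time, one finds the contraction inequality of Bolley-Gentil-Guillin-Kuwada \cite{BGGK}. Its gain is quadratic in the difference of the entropies, and it leads to Theorem \ref{sobolev}.
The new point is to diffuse \textit{one end after the other}, which makes the gain linear.
That cone points accelerate the Wasserstein contraction of the heat flow was already exploited by Erbar-Sturm \cite{ES}.

Section 2 collects the facts that we use about $\RCD$ spaces and their heat flow.
Section 3 contains the estimates for one point, for two points and for a chain.
In Section 4 we deduce the results stated above and construct the examples.

\section{Preliminaries}
\subsection{Notation.}
Geodesics have unit speed, balls are open, and $r_x:=d(x,\cdot)$.
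Let $\mathcal P_2$ be the space of Borel probability measures on $X$ with finite second moment, and let $W$ be the $L^2$-Wasserstein distance. Thus $W(\delta_x,\nu)^2=\int r_x^2\,d\nu$.
For $\nu\in\mathcal P_2$ put $\Ent(\nu):=\int\rho\log\rho\,d\upsilon$ if $\nu=\rho\upsilon$, and $\Ent(\nu):=\infty$ otherwise. We write
\[
U(\nu):=\exp(-\Ent(\nu)/N)\in[0,\infty).
\]

\subsection{$\RCD$ spaces and their density.}
We refer to \cite{AGS,EKS} for the definition of an $\RCD(K,N)$ space; its measure is assumed to have full support.
The class is closed under pointed measured Gromov-Hausdorff convergence.
After decreasing $K$ and rescaling the distance, \textit{we may and do assume $K=-N$} in Sections 2 and 3 and in the proofs of Theorems \ref{main} and \ref{sobolev}.

By the Bishop-Gromov inequality \cite{St}, $\upsilon(B_r(x))/V_{K,N}(r)$ is nonincreasing in $r$. Here the model volume satisfies $V_{K,N}(r)\sim\omega_Nr^N$ as $r\to0$ and $V_{K,N}(r)\le\omega_Nr^Ne^{Nr}$.
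Hence
\[
\Theta(x)=\sup_{r>0}\frac{\upsilon(B_r(x))}{V_{K,N}(r)},
\]
and $\Theta$ is lower semicontinuous.

If $N=n$ and $\upsilon=H^n$, then $\Theta\le1$, with equality exactly at the regular points. Moreover, volumes of balls converge along noncollapsed sequences. See \cite{CC,DG}.
In general, if a measured tangent cone is isometric to $\R^k$, then its measure is a multiple of the Lebesgue measure, by the splitting theorem \cite{Gi}.

\subsection{Heat flow.}
For $\mu\in\mathcal P_2$ the heat flow $t\mapsto h_t\mu$ is $W$-continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$.
On $(0,\infty)$ its entropy is finite, continuous and nonincreasing \cite{AGS}.
We abbreviate
\[
E_x(t):=\Ent(h_t\delta_x),\qquad U_x(t):=U(h_t\delta_x).
\]
For $K=-N$ the evolution variational inequality $\mathrm{EVI}_{K,N}$ reads as follows.

\begin{theorem}[Erbar-Kuwada-Sturm, {\cite[Theorem 3.17]{EKS}}]
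Let $\mu,\nu\in\mathcal P_2$ with $\Ent(\nu)<\infty$, and put $S(t):=\sinh^2(W(h_t\mu,\nu)/2)$. Then
\[
S'(t)-NS(t)\le\frac N2\left(1-\frac{U(\nu)}{U(h_t\mu)}\right)\qquad\text{for a.e. }t>0.
\]
\end{theorem}

Since $2S=\cosh W-1$, integration gives, for $0\le s\le t$,
\begin{equation}\label{evi}
e^{-Nt}\cosh W(h_t\mu,\nu)\le e^{-Ns}\cosh W(h_s\mu,\nu)-N\int_s^te^{-N\sigma}\frac{U(\nu)}{U(h_\sigma\mu)}\,d\sigma .
\end{equation}
This remains true when $\Ent(\nu)=\infty$: approximate $\nu$ by measures of finite entropy and discard the last term.
In particular, for all $\mu,\nu\in\mathcal P_2$,
\begin{equation}\label{evi2}
\cosh W(h_t\mu,\nu)\le e^{Nt}\cosh W(\mu,\nu)-NU(\nu)\int_0^t\frac{ds}{U(h_s\mu)} .
\end{equation}
For Dirac masses this yields
\begin{equation}\label{dirac}
\cosh W(h_t\delta_x,\delta_y)\le e^{Nt}\cosh d(x,y),\qquad \int r_x^2\,d(h_t\delta_x)\le2(e^{Nt}-1).
\end{equation}

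Two facts about the heat kernel $p_t$, defined by $h_t\delta_x=p_t(x,\cdot)\upsilon$, are needed only for (2) of Theorem \ref{sobolev}.
First, by Jiang-Li-Zhang \cite{JLZ}, there is $C=C(N)$ such that
\begin{equation}\label{gauss}
C^{-1}e^{-d(x,y)^2/3t}\le\upsilon(B_{\sqrt t}(x))\,p_t(x,y)\le Ce^{-d(x,y)^2/5t}\qquad(0<t\le1).
\end{equation}
Second, by Ambrosio-Honda-Tewodrose \cite{AHT}, along a pointed measured Gromov-Hausdorff convergent sequence of $\RCD(K,N)$ spaces we have $p_t(x_i,y_i)\to p_t(x,y)$ whenever $x_i\to x$ and $y_i\to y$.

\section{Heat flow along a geodesic}
\subsection{One point.}
The density can be read off from the entropy of the heat flow.

\begin{proposition}\label{density}
For every $x\in X$,
\[
\lim_{t\to0}\frac{U_x(t)}{\sqrt t}=c(x):=\sqrt{4\pi e}\;\Theta(x)^{1/N}\in(0,\infty].
\]
\end{proposition}

\begin{proof}
Taking $\mu=\delta_x$ in \eqref{evi2} and using $\cosh\ge1$, we have for every $\nu\in\mathcal P_2$
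\begin{equation}\label{test}
NU(\nu)\int_0^t\frac{ds}{U_x(s)}\le e^{Nt}\cosh W(\delta_x,\nu)-1 .
\end{equation}
Let $\nu$ be the normalized restriction of $\upsilon$ to $B_{\sqrt t}(x)$. Then $W(\delta_x,\nu)^2\le t$. Since $U_x$ is nondecreasing, \eqref{test} gives
\begin{equation}\label{rough}
\upsilon(B_{\sqrt t}(x))^{1/N}\le C(N)\,U_x(t)\qquad(0<t\le1).
\end{equation}
This settles the case $\Theta(x)=\infty$.

Assume $\Theta(x)<\infty$ and write $c=c(x)$. Put
\[
I_t:=\int e^{-r_x^2/4t}d\upsilon,\qquad \nu_t:=I_t^{-1}e^{-r_x^2/4t}\upsilon .
\]
Integrals of functions of $r_x$ can be expressed through $\upsilon(B_r(x))$, which is at most $\Theta(x)V_{K,N}(r)$.
So dominated convergence gives, as $t\to0$,
\[
I_t\sim\Theta(x)(4\pi t)^{N/2},\qquad W(\delta_x,\nu_t)^2\sim2Nt .
\]
By Jensen's inequality, $\Ent(\mu)\ge-\log I_t-\frac1{4t}\int r_x^2\,d\mu$ for all $\mu\in\mathcal P_2$, with equality for $\mu=\nu_t$.
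Hence $U(\nu_t)\sim c\sqrt t$, and by \eqref{dirac}
\begin{equation}\label{upper}
U_x(t)\le(c+o(1))\sqrt t .
\end{equation}

For $\nu=\nu_t$ the right side of \eqref{test} is $(2N+o(1))t$. Therefore $\int_0^tds/U_x(s)\le(2/c+o(1))\sqrt t$.
The reverse inequality follows from \eqref{upper}. For fixed $0<\lambda<1$ we conclude that
\[
\frac{(1-\lambda)t}{U_x(t)}\le\int_{\lambda t}^t\frac{ds}{U_x(s)}=\frac2c\bigl(1-\sqrt\lambda+o(1)\bigr)\sqrt t .
\]
Thus $\liminf_{t\to0}U_x(t)/\sqrt t\ge c(1+\sqrt\lambda)/2$. Now let $\lambda\to1$.
\end{proof}

By \eqref{rough} and the Bishop-Gromov inequality, $E_x(t)=O(|\log t|)$ as $t\to0$. So $\mathcal E_\tau(x)$ is finite.

\begin{proposition}\label{regular}
If all tangent cones at $x$ are isometric to $\R^k$, then
\[
\lim_{r\to0}\frac{\log\upsilon(B_r(x))}{\log r}=k,\qquad
\lim_{r\to0}\bigl(\mathcal E_{r^2}(x)+\log\upsilon(B_r(x))\bigr)=c_k,
\]
where $c_k$ depends only on $k$.
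\end{proposition}

\begin{proof}
The spaces $(X,r^{-1}d,\upsilon/\upsilon(B_r(x)),x)$ converge to $\R^k$ with the measure $H^k/\omega_k$.
Hence $\upsilon(B_{\lambda r}(x))/\upsilon(B_r(x))\to\lambda^k$ for every $\lambda>0$, which gives the first limit.

The quantity $b(r):=E_x(r^2)+\log\upsilon(B_r(x))$ is the entropy of the heat kernel at time $1$ in the rescaled space.
These kernels converge locally uniformly. By \eqref{gauss} and the Bishop-Gromov inequality, the tails of their entropy integrals are uniformly small.
So $b(r)$ tends to a constant depending only on $k$. Finally,
\[
\mathcal E_{r^2}(x)+\log\upsilon(B_r(x))=\int_0^1\left(b(\sqrt\lambda\,r)+\log\frac{\upsilon(B_r(x))}{\upsilon(B_{\sqrt\lambda\,r}(x))}\right)d\lambda .
\]
For small $r$ the integrand is bounded by $C(1+|\log\lambda|)$, and dominated convergence applies.
\end{proof}

\subsection{Two points.}
For $x\ne y$ and $\tau>0$ we measure the contraction by
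\[
D_\tau(x,y):=\cosh d(x,y)-\cosh W(h_\tau\delta_x,h_\tau\delta_y),
\]
which is symmetric in $x$ and $y$. The next estimate is the key to Theorem \ref{main}.

\begin{proposition}\label{linear}
If $\Theta(y)<\infty$, then
\[
\liminf_{\tau\to0}\frac{D_\tau(x,y)}\tau\ge2N\left(\Bigl(\frac{\Theta(x)}{\Theta(y)}\Bigr)^{1/N}-\cosh d(x,y)\right).
\]
\end{proposition}

\begin{proof}
First diffuse $\delta_x$ while keeping $\delta_y$ fixed; this is \eqref{dirac}.
Then diffuse $\delta_y$ while keeping $h_\tau\delta_x$ fixed; this is \eqref{evi2} with $\mu=\delta_y$ and $\nu=h_\tau\delta_x$. Together they give
\[
\cosh W(h_\tau\delta_x,h_\tau\delta_y)\le e^{2N\tau}\cosh d(x,y)-NU_x(\tau)\int_0^\tau\frac{ds}{U_y(s)} .
\]
By Proposition \ref{density}, $\tau^{-1}U_x(\tau)\int_0^\tau ds/U_y(s)\to2c(x)/c(y)\in(0,\infty]$.
\end{proof}

Diffusing both points together gives a form of the contraction inequality of \cite{BGGK}. We include the derivation.

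\begin{proposition}\label{quadratic}
For every $\tau>0$,
\[
D_\tau(x,y)\ge\frac\tau N|\mathcal E_\tau(x)-\mathcal E_\tau(y)|^2-(e^{2N\tau}-1)(\cosh d(x,y)-1).
\]
\end{proposition}

\begin{proof}
Put $\Phi(s,t):=e^{-N(s+t)}\cosh W(h_s\delta_x,h_t\delta_y)$.
For $0<\tau_0<\tau$, join $(\tau_0,\tau_0)$ to $(\tau,\tau)$ by a staircase along the diagonal, and apply \eqref{evi} to each horizontal and each vertical step.
The functions $U_x,U_y$ are positive and continuous on $[\tau_0,\tau]$. Letting the mesh and then $\tau_0$ tend to zero, we get
\[
\Phi(\tau,\tau)\le\cosh d(x,y)-N\int_0^\tau e^{-2Ns}\left(\frac{U_y(s)}{U_x(s)}+\frac{U_x(s)}{U_y(s)}\right)ds .
\]
The bracket equals $2\cosh((E_x-E_y)/N)$, which is at least $2+N^{-2}(E_x-E_y)^2$. Multiplying by $e^{2N\tau}$ gives
\[
\cosh W(h_\tau\delta_x,h_\tau\delta_y)\le e^{2N\tau}\cosh d(x,y)-(e^{2N\tau}-1)-\frac1N\int_0^\tau(E_x-E_y)^2ds .
\]
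The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\subsection{Chains.}
Minimality of the geodesic enters only through the following bound, whose right side does not depend on the number of points.

\begin{proposition}\label{chain}
Let $\gamma:[0,L]\to X$ be a minimal geodesic, let $0<t_0<\dots<t_l<L$, and put $x_i:=\gamma(t_i)$. Then for every $\tau>0$,
\[
\sum_{i=1}^l\frac{D_\tau(x_{i-1},x_i)}{\sinh(t_i-t_{i-1})}\le(e^{N\tau}-1)\bigl(\coth t_0+\coth(L-t_l)\bigr).
\]
\end{proposition}

\begin{proof}
Write $\mu_i:=h_\tau\delta_{x_i}$. The triangle inequality gives
\[
L\le W(\delta_{\gamma(0)},\mu_0)+\sum_{i=1}^lW(\mu_{i-1},\mu_i)+W(\mu_l,\delta_{\gamma(L)}).
\]
By convexity of $\cosh$, we have $w\le\ell+(\cosh w-\cosh\ell)/\sinh\ell$ for all $w\ge0$ and $\ell>0$. With \eqref{dirac} this yields
\begin{align*}
W(\delta_{\gamma(0)},\mu_0)&\le t_0+(e^{N\tau}-1)\coth t_0,\\
W(\mu_{i-1},\mu_i)&\le t_i-t_{i-1}-D_\tau(x_{i-1},x_i)/\sinh(t_i-t_{i-1}),\\
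W(\mu_l,\delta_{\gamma(L)})&\le L-t_l+(e^{N\tau}-1)\coth(L-t_l).
\end{align*}
Adding these inequalities proves the proposition.
\end{proof}

\section{Applications}
\subsection{Constancy of the density.}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<s<t<L$ and put $\Lambda:=\coth s+\coth(L-t)$.
Proposition \ref{chain} with $l=1$ shows that $\limsup_{\tau\to0}D_\tau(\gamma(s),\gamma(t))/\tau<\infty$.
By Proposition \ref{linear}, if one of $\Theta(\gamma(s))$ and $\Theta(\gamma(t))$ is finite, then so is the other.
Thus $\Theta\circ\gamma$ is either infinite on all of $(0,L)$ or finite on all of $(0,L)$. Assume the latter.

Divide $[s,t]$ into $l$ intervals of length $\ell=(t-s)/l$, and let $x_0,\dots,x_l$ be the corresponding points of $\gamma$.
Apply Proposition \ref{linear} to each pair of neighbors, with $x$ the point of larger density. Since $e^z\ge1+z$,
\[
\liminf_{\tau\to0}\frac{D_\tau(x_{i-1},x_i)}\tau\ge2\left|\log\frac{\Theta(x_i)}{\Theta(x_{i-1})}\right|-2N(\cosh\ell-1).
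\]
Divide the inequality of Proposition \ref{chain} by $\tau$ and let $\tau\to0$ with $l$ fixed. We obtain
\[
\left|\log\frac{\Theta(\gamma(t))}{\Theta(\gamma(s))}\right|
\le\sum_{i=1}^l\left|\log\frac{\Theta(x_i)}{\Theta(x_{i-1})}\right|
\le\frac{N\Lambda}2\sinh\ell+Nl(\cosh\ell-1).
\]
The right side tends to $0$ as $l\to\infty$. Hence $\Theta\circ\gamma$ is constant on $(0,L)$.
The statement about the endpoints follows from the lower semicontinuity of $\Theta$.
\end{proof}

\begin{remark}
Theorem \ref{main} contains the almost everywhere statement recalled in Section 1.
Fix $x\in X$. By the measure contraction property \cite{St}, almost every $y$ is an interior point of a minimal geodesic starting at $x$. For such $y$ we have $\Theta(y)\ge\Theta(x)$.
It follows that $\Theta=\sup_X\Theta$ almost everywhere.
If this value is finite, then $\upsilon=\Theta H^N$ by \cite{DG}, so $\upsilon$ is a constant multiple of $H^N$.
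This was conjectured in \cite{DG} and first proved in \cite{Ho2,BGHZ}.
\end{remark}

\subsection{The noncollapsed case.}

\begin{proof}[Proof of Corollary \ref{convex}]
Here $0<\Theta\le1$ and $\mathcal R=\{\Theta=1\}$. All three assertions therefore follow from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{effective}]
Suppose that the inequality fails for $M_i,\gamma_i,L_i,t_i$ and radii $r_i\to0$.
Then $\vol\,B_1(\gamma_i(0))>\epsilon V(1)$, so a subsequence of $(M_i,\gamma_i(0))$ converges to a noncollapsed limit.
We may assume that $\gamma_i$ converges to a minimal geodesic $\gamma$ of length $L$, and that $t_i\to t\le L-\epsilon$.
The Bishop-Gromov inequality and volume convergence give, for each fixed $r>0$,
\[
\frac{H^n(B_r(\gamma(t)))}{V(r)}\le\liminf_{i\to\infty}\frac{\vol\,B_{r_i}(\gamma_i(t_i))}{V(r_i)}
\le\frac{H^n(B_1(\gamma(0)))}{V(1)}-\epsilon\le\Theta(\gamma(0))-\epsilon .
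\]
Thus $\Theta(\gamma(t))\le\Theta(\gamma(0))-\epsilon$ with $t<L$. This contradicts Theorem \ref{main}.
\end{proof}

\begin{remark}
On a three-dimensional noncollapsed Ricci limit space, a tangent cone at an interior point of a geodesic is a metric cone which splits off a line and has no boundary \cite[Sections 5 and 6]{CC}.
It is thus the product of $\R$ with the cone over a circle of length $2\pi\Theta$.
So in this dimension the tangent cones along the interior of a geodesic are all isometric, as in \cite{Pe}.
\end{remark}

\subsection{The general case.}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Let $\delta\le t_0<\dots<t_l\le L-\delta$ be arbitrary, and put $x_i:=\gamma(t_i)$ and $\ell_i:=t_i-t_{i-1}$.
Note that $(\cosh\ell-1)/\sinh\ell\le\ell/2$. So Propositions \ref{quadratic} and \ref{chain} give
\[
\frac\tau N\sum_{i=1}^l\frac{|\mathcal E_\tau(x_i)-\mathcal E_\tau(x_{i-1})|^2}{\sinh\ell_i}\le2(e^{N\tau}-1)\coth\delta+\frac L2(e^{2N\tau}-1).
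\]
Since $\sinh\ell_i\le\ell_i\cosh L$, for bounded $\tau$ we get
\begin{equation}\label{riesz}
\sum_{i=1}^l\ell_i^{-1}|\mathcal E_\tau(x_i)-\mathcal E_\tau(x_{i-1})|^2\le C,
\end{equation}
with $C$ independent of the partition. By F. Riesz's characterization of $H^{1,2}$, this is (1).

Now suppose that the tangent cones at $x_i$ are isometric to $\R^{k_i}$.
By \eqref{riesz} and the second limit in Proposition \ref{regular}, $\log\upsilon(B_r(x_i))-\log\upsilon(B_r(x_{i-1}))$ stays bounded as $r\to0$.
The first limit then shows that all $k_i$ are equal. So the constants $c_{k_i}$ cancel in \eqref{riesz}, and (2) follows.
\end{proof}

\subsection{Collapsed examples.}
We now prove Theorem \ref{example}.
As in Lott \cite{Lo}, we produce a weight by collapsing a warped sphere.
The positivity of curvature comes from a superharmonic time change in the sense of Sturm \cite{St2}.
Using transversal positivity to vary the geometry along a geodesic follows the examples of \cite{CN}.
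In our construction, the curvature around $\gamma(t)$ is spread thinly over all scales when $t\in Z$. When $t\notin Z$, part of it is gathered at a sparse sequence of scales.

\smallskip
\textit{Step 1: a curvature formula.}
Let $u,v$ be smooth functions of $(t,y)\in\R\times\R^3$, and put
\[
g:=dt^2+e^{2u}dy^2,\qquad\phi:=3u-v,\qquad\hat g:=g+\eta^2e^{-\phi}g_{S^2}\quad(\eta>0).
\]
The volume measure of $\hat g$ projects to a multiple of $e^v\,dt\,dy$.
The Ricci tensor of $\hat g$ has no mixed terms between $\R^4$ and $S^2$.
On unit vectors tangent to $S^2$ it equals $\eta^{-2}e^\phi$ up to an error of size $O(|\nabla\phi|^2+|\mathrm{Hess}_\phi|)$.
On $\R^4$ it equals
\[
T:=\Ric_g+\mathrm{Hess}_\phi-\tfrac12d\phi\otimes d\phi .
\]

Let $D$ be the Euclidean derivative in $y$, let $\Delta_0:=\sum_j\partial_{y_j}^2$, and let $I$ be the identity matrix.
The slices $\{t\}\times\R^3$ have shape operator $u_tI$. The Gauss and Codazzi equations and the formula for a conformal change give the three blocks of $T$:
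\begin{equation}\label{blocks}
\begin{split}
T_{tt}&=-v_{tt}-3u_t^2-\tfrac12\phi_t^2,\\
T_{ty}&=D(u_t-v_t)-(u_t+\tfrac12\phi_t)D\phi,\\
T_{yy}&=-(\Delta_0u)I+D^2(2u-v)+Q-(u_{tt}+u_tv_t)e^{2u}I,
\end{split}
\end{equation}
where
\[
Q=Du\otimes Du-Du\otimes D\phi-D\phi\otimes Du-\tfrac12D\phi\otimes D\phi+\bigl(\langle Du,D\phi\rangle-|Du|^2\bigr)I .
\]

\smallskip
\textit{Step 2: the choice of $u$ and $v$.}
From now on $C$ and $c$ denote positive constants which may depend on $Z$ and $f$, but not on the parameter $\epsilon$ introduced below.

Choose a smooth $\lambda:\R\to[0,1/2]$ with $\lambda',\lambda''$ bounded and $\lambda^{-1}(0)=Z$. Since $\lambda\ge0$, we have $(\lambda')^2\le C\lambda$.
For $\sigma\ge0$ let
\[
\alpha_0(\sigma):=\frac{2\pi a}{\sqrt{\sigma+4}},\qquad
\alpha_1(\sigma):=a\sum_{j=1}^\infty\frac1{\cosh((\sigma-j^2)/4)},
\]
where $a>0$ is so small that $\alpha_0,\alpha_1\le1/200$.
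Both functions have integral $4\pi a\sqrt\sigma+O(1)$ over $[0,\sigma]$. Put
\[
\alpha(t,\sigma):=(1-\lambda(t))\alpha_0(\sigma)+\lambda(t)\alpha_1(\sigma),\qquad A(t,\sigma):=\int_0^\sigma\alpha(t,s)\,ds .
\]
For $\sigma\ge1$ we then have
\begin{equation}\label{alpha}
\begin{gathered}
c\sigma^{-1/2}\le\alpha\le1/200,\qquad|\alpha_\sigma|\le\alpha/4,\qquad\alpha_t^2\le C\alpha,\\
0\le A\le C\sqrt\sigma,\qquad|A_t|+|A_{tt}|\le C .
\end{gathered}
\end{equation}

Let $\zeta\ge0$ be a smooth function supported in $[-1,1]$ with integral $1$. For $\sigma\ge1$ put
\[
F(t,\sigma):=-\frac13\int\zeta(z)f(t-z/\sigma)\,dz .
\]
The function $F$ is bounded and uniformly $1/2$-H\"older in $t$, and $F(\cdot,\sigma)\to-f/3$ uniformly as $\sigma\to\infty$.
Each of $F_t$, $\sigma F_{t\sigma}$, $\sigma^{-1}F_{tt}$, $\sigma^2F_\sigma$ and $\sigma^3F_{\sigma\sigma}$ is the convolution of $f'$ with $\sigma\kappa(\sigma\,\cdot)$ for some fixed smooth $\kappa$ supported in $[-1,1]$.
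The Cauchy-Schwarz inequality therefore gives
\begin{equation}\label{F}
|F_t|\le C\sigma^{1/2},\qquad|F_{tt}|\le C\sigma^{3/2},\qquad|F_\sigma|+|F_{\sigma\sigma}|\le C\sigma^{-3/2}.
\end{equation}
For the same reason
\[
G(t):=\sup_{\sigma\ge1}\bigl(|F_t|+\sigma|F_{t\sigma}|\bigr)
\]
has compact support and is dominated by a multiple of the Hardy-Littlewood maximal function of $f'$. So $G\in L^2(\R)$.
Define $\psi$ by $\psi''=-40G^2$ and $\psi(0)=\psi'(0)=0$. It is Lipschitz.

For $0<\epsilon<1/10$ let $G_\epsilon$ be the same supremum taken over $1\le\sigma\le\log(1/\epsilon)$. It is continuous and increases to $G$ as $\epsilon\to0$.
Choose smooth $\psi_\epsilon$ with $\psi_\epsilon(0)=\psi_\epsilon'(0)=0$ such that $\psi_\epsilon''$ has compact support and
\[
\psi_\epsilon''\le-40G_\epsilon^2,\qquad\|\psi_\epsilon''+40G_\epsilon^2\|_{L^1}\le\epsilon .
\]
Then $\psi_\epsilon\le0$, $|\psi_\epsilon'|\le C$, and $\psi_\epsilon\to\psi$ locally uniformly.

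Finally let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We set
\begin{equation}\label{uv}
\sigma:=-\tfrac12\log(|y|^2+\epsilon^2),\quad u:=\chi(\sigma)(A+F),\quad v:=2\chi(\sigma)A+\psi_\epsilon(t).
\end{equation}

\begin{claim}\label{lower}
$T\ge-Cg$, uniformly in $\epsilon$.
\end{claim}

\begin{proof}
Direct differentiation gives, in the operator norm,
\[
|D\sigma|\le e^\sigma,\qquad|D^2\sigma|\le e^{2\sigma},\qquad-\Delta_0\sigma\ge e^{2\sigma}.
\]
We first work in the region $\sigma\ge\sigma_0$, where $\sigma_0\ge2$ is large and independent of $\epsilon$. There
\[
\phi=A+3F-\psi_\epsilon,\qquad 2u-v=2F-\psi_\epsilon .
\]
By \eqref{alpha} and \eqref{F}, we have $-\Delta_0A\ge\frac34\alpha e^{2\sigma}$ and $|Du|,|D\phi|\le2\alpha e^\sigma$. Hence $|Q|\le22\alpha^2e^{2\sigma}\le\frac18\alpha e^{2\sigma}$.
The remaining terms of $T_{yy}$ are bounded by
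\[
C\sigma^{-3/2}e^{2\sigma}+C\sigma^{3/2}e^{C\sqrt\sigma}\le\tfrac18\alpha e^{2\sigma}.
\]
It follows that $T_{yy}\ge\frac12\alpha e^{2\sigma}I$.

We may assume $\sigma^{-2}\le\alpha$ in this region. Then \eqref{blocks} also gives
\begin{align*}
T_{tt}&\ge-\psi_\epsilon''-15G_\epsilon^2-C,\\
|T_{ty}|&\le e^\sigma\bigl(|F_{t\sigma}|+|\alpha_t|+5\alpha|F_t|+C\alpha\bigr)\le\sqrt\alpha\,e^\sigma(2G_\epsilon+C).
\end{align*}
For a vector $w=\xi\partial_t+z$ with $z\in\R^3$, completing the square in $z$ yields
\[
T(w,w)\ge\left(T_{tt}-\frac{2|T_{ty}|^2}{\alpha e^{2\sigma}}\right)\xi^2\ge\bigl(-\psi_\epsilon''-31G_\epsilon^2-C\bigr)\xi^2\ge-C\xi^2 .
\]

In the region $\sigma\le\sigma_0$, the functions $u$ and $v-\psi_\epsilon$ are bounded in $C^2$ uniformly in $\epsilon$.
Since $|\psi_\epsilon'|\le C$ and $\psi_\epsilon''\le0$, the bound follows directly from \eqref{blocks}.
\end{proof}

\textit{Step 3: the limit space.}
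For fixed $\epsilon$ the metric $g$ is complete, $\phi$ is bounded below, and $\nabla\phi$ and $\mathrm{Hess}_\phi$ are bounded.
We can therefore choose $\eta=\eta(\epsilon)$ so that the spheres have radius at most $\epsilon$ and $\Ric_{\hat g}\ge0$ in their directions.
By Claim \ref{lower}, the metrics $\hat g$ have a uniform lower Ricci bound.

Let $u_0,v_0$ be given by \eqref{uv} with $\epsilon=0$ and with $\psi$ in place of $\psi_\epsilon$.
Away from the axis $\{y=0\}$, the functions $u,v$ converge locally uniformly to $u_0,v_0$.
For $|y|\le1$ we have $e^u\le C|y|^{-1/2}$ and $e^v\le C|y|^{-1}$, uniformly in $\epsilon\ge0$.
So the measures $e^v\,dt\,dy$ converge to $e^{v_0}dt\,dy$.

The distances converge as well. Indeed, suppose that a curve meets the tube $\{|y|\le\rho\}$.
Replace its part between the first and the last visit by a radial segment, a segment of the axis, and another radial segment.
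Since $g\ge dt^2$, this increases its length by at most $C\sqrt\rho$. The length of the axial segment does not depend on $\epsilon$.

Thus $(\R^4\times S^2,\hat g)$ converges to $X=\R^4$ with the length metric of $dt^2+e^{2u_0}dy^2$, and $\upsilon$ is a multiple of $e^{v_0}dt\,dy$.
The curve $\gamma(t):=(t,0)$ is a line. A curve from $\gamma(s)$ to $\gamma(t)$ which leaves the axis is longer than $|t-s|$. This proves (1).

\smallskip
\textit{Step 4: tangent cones along the axis.}
Fix $t\in\R$. For small $r$ define $\sigma_r=\sigma_r(t)$ by
\[
\sigma_r-(A+F)(t,\sigma_r)=-\log r ,
\]
so that $\sigma_r\to\infty$ as $r\to0$.
We use the coordinates $(\theta,z)\mapsto(t+r\theta,e^{-\sigma_r}z)$.
In them the metric rescaled by $r^{-2}$ is $d\theta^2+e^{2w_r}dz^2$, and $e^{v_0}dt\,dy$ becomes
\[
r^4\exp\bigl(-A(t,\sigma_r)+f(t)+\psi(t)+o(1)\bigr)\,e^{2w_r}\,d\theta\,dz .
\]
Here, uniformly on bounded sets,
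\[
w_r(\theta,z)=\int_0^{-\log|z|}\alpha(t,\sigma_r+s)\,ds+o(1).
\]
In particular $|w_r|\le\frac1{200}\bigl|\log|z|\bigr|+o(1)$.
This bound keeps balls of fixed radius inside bounded coordinate sets, and it allows the tube argument of Step 3.
So locally uniform convergence of $w_r$ on $\{z\ne0\}$ implies convergence of the rescaled distances and of the measures $e^{2w_r}d\theta\,dz$.

Let $t\notin Z$, and choose the radii with $\sigma_r=j^2$. As $j\to\infty$, $w_r$ converges to
\[
w(z)=\int_0^{-\log|z|}\beta(s)\,ds,\qquad\beta(s):=\frac{a\lambda(t)}{\cosh(s/4)}>0 .
\]
On $\{z\neq0\}$ the resulting tangent cone is smooth. With $\beta$ evaluated at $-\log|z|$, its scalar curvature is
\[
-e^{-2w}(4\Delta_0w+2|Dw|^2)\ge e^{-2w}|z|^{-2}(3\beta-2\beta^2)>0 .
\]
Hence $\gamma(t)$ is not regular.

Let $t\in Z$. Then $\alpha(t,\cdot)=\alpha_0$ tends to $0$ at infinity, so $w_r\to0$. Every tangent cone at $\gamma(t)$ is therefore $\R^4$, which completes the proof of (2).
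Moreover, with a constant $c$ independent of $t\in Z$,
\[
\upsilon(B_r(\gamma(t)))=c\,r^4\exp\left(-\int_0^{\sigma_r(t)}\alpha_0+f(t)+\psi(t)+o(1)\right).
\]
For $s,t\in Z$ the difference $\sigma_r(t)-\sigma_r(s)$ stays bounded, because $F$ is bounded and $\alpha_0\le1/200$.
Hence $\int_{\sigma_r(s)}^{\sigma_r(t)}\alpha_0\to0$. This gives (3) and completes the proof of Theorem \ref{example}. \qed

\end{document}
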